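\documentclass[a4paper,reqno,12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}[1]{{\mathbb R}^{#1}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\C}{{\mathcal C}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\vspace*{2cm}
\begin{center}
{\bf A DIMENSION-FREE GAP IN THE ESTIMATE FOR THE ENDS\\
OF MINIMAL SUBMANIFOLDS IN EUCLIDEAN SPACE}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace*{1cm}

{\small
We show that an end of a properly immersed minimal submanifold of $\R{n}$ has
density either equal to $1$ or greater than $1.07$, whatever the dimension and
the codimension. This sharpens the estimates of Tkachev and Q.~Chen for the
number of ends in terms of the projective volume. The main step is a density gap
for minimal cones with an absolute constant. We also show that the values of the
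projective volume do not form a discrete set in dimensions $p\ge3$.
\par}

\vspace*{0.7cm}

Throughout the paper $\M=(M,x)$ is a $p$-dimensional minimal surface, $p\ge2$,
properly immersed in $\R{n}$, whose boundary is compact or empty. Its
{\it number of ends} $\ell(M)$ is the supremum, over compact sets $F\subset M$,
of the number of components of $M\setminus F$ that are not relatively compact.
Its {\it projective volume} is
$$
V_p(\M)=\lim_{R\to\infty}\frac1{\ln R}\int\limits_{|x-z|<R}\frac1{|x-z|^p},
\qquad z\notin x(M).
$$
The limit exists and is independent of $z$ \cite{T}. If $\omega_p$ denotes the
volume of the unit sphere $S^{p-1}$, then $V_p(\M)/\omega_p$ is the density of
$\M$ at infinity.

V.G.~Tkachev \cite{T} proved that $\ell(M)\le 2^pV_p(\M)/\omega_p$, and
Q.~Chen \cite{C} removed the factor $2^p$ for surfaces without boundary. Chen's
inequality is an equality for planes and catenoids, so its coefficient is
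optimal. It gives every end the same weight, however. Call an end {\it simple} if
its own density at infinity is $1$, and let $\ell^*(M)$ be the number of ends
that are not simple. The simple ends are those which, outside a compact set, are
graphs over the exterior of a ball in a $p$-plane, with gradient tending to zero
(see \cite{A}, \cite{AA}, \cite{Si2}; our proofs do not use this description).
Our main result is the inequality
\begin{equation}
\ell(M)+(\vartheta-1)\,\ell^*(M)\le\frac{V_p(\M)}{\omega_p},
\qquad \vartheta=\exp\frac{3}{16e}=1.0714\ldots,
\label{main}
\end{equation}
which holds with the same $\vartheta$ for all $p$ and $n$.

With a constant depending on $p$ and $n$, such an inequality follows from Allard's
theorem \cite{A}. Explicit constants come from lower bounds for the ratio
$\vol\Sigma/\vol S^m$, where $\Sigma^m$ is a closed minimal submanifold of a unit
sphere that is not totally geodesic. The first such bound is due to Cheng, Li and
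Yau \cite{CLY}; see also \cite{DGL}. The best bound known to us that covers all
codimensions for large $m$ is that of Ge and Li \cite{GL}. It is
$1+\varepsilon_m$ with $\varepsilon_m<1/(104\,m(m+2)^2)$.

Much more is known in two extreme cases. For hypersurfaces the least volume is
that of a Clifford product. This was proved in \cite{MN} for $m=2$, and in the
recent preprint \cite{O} for all $m$. Wang and Xie \cite{WX} show that the volume
exceeds that of the least Clifford product when $m\ge4$ and $\Sigma$ is linearly
full in $S^N$, $N\ge3m-1$. Between these cases, already in codimension two, the
gaps known to us tend to zero as $m\to\infty$.

In part 1 we prove that the ratio is always at least $\vartheta$. As in \cite{GL},
we start from a point of maximal curvature and use Simons' identity. We replace
the pointwise derivative estimates of \cite{GL} by averages along Brownian paths,
and the dimension then drops out. In part 2 we deduce (\ref{main}), and answer a
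question of \cite{T} on the values of the projective volume. Part 3 contains the
integral-geometric form of (\ref{main}).

We do not determine the best constant in (\ref{main}). We show that it lies
between $\vartheta$ and $\sqrt2$, and we expect it to be $\sqrt2$.

\vspace*{1cm}
\noindent
{\bf 1. The projective volume of minimal cones}
\vspace*{0.5cm}

Let $B_z(R)$ be the open ball with centre $z$ and radius $R$, and let $v(R)$ be
the volume of $\{|x|<R\}\subset M$. Put $c=\int_{\partial M}\langle x,\nu\rangle$,
where $\nu$ is the outer conormal. Since ${\rm div}\,x^\top=p$, the divergence
theorem and the coarea formula give $p\,v(R)-c\le Rv'(R)$ for almost all large
$R$. Hence $(v(R)-c/p)R^{-p}$ is eventually nondecreasing, and the {\it density}
$$
\Theta(\M)=\lim_{R\to\infty}\frac{p\,v(R)}{\omega_pR^p}\in[0,\infty]
$$
exists. Integrating $\int R^{-p}\,dv(R)$ by parts, we find
\begin{equation}
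V_p(\M)=\omega_p\,\Theta(\M).
\label{dens}
\end{equation}

By a {\it minimal cone} we mean a nonzero stationary integral varifold $\C$ in
$\R{n}$ that is invariant under the dilations centred at $0$. Its density
$\Theta(\C)$ is defined by the same formula. We need three standard facts about a
$p$-dimensional minimal cone and a point $z$ of its support \cite{A}, \cite{Si1}.

\begin{enumerate}
\item[(i)] The mass of $B_z(R)$ lies between $\omega_pR^p/p$ and
$\Theta(\C)\,\omega_pR^p/p$ for all $R>0$.
\item[(ii)] If $z\ne0$ and $p\ge2$, every tangent cone at $z$ is the product of a
line and a $(p-1)$-dimensional minimal cone. The density of the latter equals the
density of $\C$ at $z$.
\item[(iii)] If the density at $z$ is $1$, then near $z$ the varifold $\C$ is a
smooth embedded minimal submanifold of multiplicity one.
\end{enumerate}

\bigskip
{\bf Theorem 1.} {\it Let $\C$ be a minimal cone in $\R{n}$ of dimension $p\ge1$.
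Then either $\C$ is a plane of multiplicity one, or
$$
\Theta(\C)\ge\vartheta=\exp\frac3{16e}.
$$
In particular, a closed minimal submanifold $\Sigma^m$ immersed in a unit sphere
of any dimension is totally geodesic or satisfies
$\vol\Sigma\ge\vartheta\vol S^m$.}

\bigskip
We first prove two lemmas about cones with a smooth link. In them
$\Sigma\subset S^{n-1}$ is a closed connected embedded minimal submanifold of
dimension $p-1\ge2$ that is not totally geodesic, and
$\C=\{r\xi:\ r>0,\ \xi\in\Sigma\}$.

Let $S$ be the squared length of the second fundamental form of $\Sigma$ in the
sphere, and let $K=\max S=S(\xi_0)>0$. For $x\in\C$ let $P_x$ and $Q_x$ be the
orthogonal projections of $\R{n}$ onto the tangent and the normal space of $\C$
at $x$. The function
$$
\varphi(x,y)=\tr(Q_xP_y)=p-\tr(P_xP_y)
$$
measures the tilt between two tangent planes. It is symmetric, nonnegative and
homogeneous of degree zero in each variable, and $\varphi(x,x)=0$.

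Let $X_t$ be the Brownian motion on $\C$ with generator
$$
\Delta=\partial_r^2+\frac{p-1}r\,\partial_r+\frac1{r^2}\,\Delta_\Sigma,
$$
started at the point $o=\sqrt K\,\xi_0$. We use its skew product form (see
\cite{H}):
\begin{equation}
X_t=r_t\,Y_{T_t},\qquad T_t=\int_0^t\frac{ds}{r_s^2}.
\label{skew}
\end{equation}
Here $r_t$ is the length of a Brownian motion in $\R{p}$ with generator
$\Delta_{\R{p}}$, $r_0=\sqrt K$, and $Y_\sigma$ is an independent Brownian motion
on $\Sigma$ with generator $\Delta_\Sigma$, $Y_0=\xi_0$. Almost surely $r_t>0$
for all $t$, so the process never reaches the vertex. The coordinate functions
are harmonic on $\C$. Therefore $X$ is a square integrable martingale in $\R{n}$
with quadratic covariation $2P_{X_t}\,dt$.

The first lemma bounds the density from below by the tilt along a Brownian path.
It retains the defect in the heat kernel comparison of \cite{CLY} as a
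Feynman--Kac weight, in the manner of \cite{ET}.

\bigskip
{\bf Lemma 1.} {\it For every $t>0$,}
\begin{equation}
\ln\Theta(\C)\ \ge\ \int_0^t\frac{da}{2(t-a)^2}\int_a^t\E\,\varphi(X_a,X_b)\,db .
\label{lem1}
\end{equation}

\bigskip
{\it Proof} of the lemma. Put
$$
\rho_\tau(x,y)=(4\pi\tau)^{-p/2}e^{-|x-y|^2/4\tau},\qquad
W_\tau(x,y)=\frac{|Q_x(y-x)|^2}{4\tau^2}.
$$
Fix $y$. By minimality $\Delta_x|x-y|^2=2p$ on $\C$, and so
$$
\Delta_x\rho_\tau=\Bigl(\frac{|P_x(y-x)|^2}{4\tau^2}-\frac p{2\tau}\Bigr)\rho_\tau,
\qquad
\partial_\tau\rho_\tau=\Bigl(\frac{|y-x|^2}{4\tau^2}-\frac p{2\tau}\Bigr)\rho_\tau .
$$
Thus $\partial_\tau\rho_\tau-\Delta_x\rho_\tau=W_\tau\rho_\tau$. Let
$$
G_b(y)=\exp\int_0^bW_{t-a}(X_a,y)\,da,\qquad 0\le b<t.
$$
By It\^o's formula the process $b\mapsto\rho_{t-b}(X_b,y)\,G_b(y)$ is a
nonnegative local martingale on $[0,t)$, hence a supermartingale. Since $G_b$
is nondecreasing in $b$, we have for $b_0<b<t$
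$$
\rho_t(o,y)\ge\E\bigl[\rho_{t-b}(X_b,y)\,G_{b_0}(y)\bigr].
$$
We integrate this inequality over $y\in\C$. The function $\rho_t(o,y)$ decreases
with $|y-o|$ and has integral $1$ over a $p$-plane through $o$. By (i), its
integral over $\C$ is at most $\Theta(\C)$. Consequently
\begin{equation}
\Theta(\C)\ge\E\int_\C\rho_{t-b}(X_b,y)\,G_{b_0}(y)\,dy .
\label{FK0}
\end{equation}

Now let $b\uparrow t$. For almost every path, $X_b$ tends to the point
$X_t\in\C$, and the surfaces $(\C-X_b)/\sqrt{t-b}$ converge locally smoothly to
the tangent plane at $X_t$. The function $G_{b_0}$ is positive and continuous in
$y$. Hence the lower limit of the inner integral in (\ref{FK0}) is at least
$G_{b_0}(X_t)$. We apply Fatou's lemma and then let $b_0\uparrow t$, which gives
\begin{equation}
\Theta(\C)\ge\E\exp\int_0^t\frac{|Q_{X_a}(X_t-X_a)|^2}{4(t-a)^2}\,da .
\label{FK}
\end{equation}
The matrix $Q_{X_a}$ is determined by the path up to time $a$, so the It\^o
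isometry yields
$$
\E\,|Q_{X_a}(X_t-X_a)|^2=2\int_a^t\E\tr(Q_{X_a}P_{X_b})\,db .
$$
Jensen's inequality applied to (\ref{FK}) now gives (\ref{lem1}).

\medskip
The second lemma shows that the tangent plane does turn, at a rate independent of
$p$ and $n$.

\bigskip
{\bf Lemma 2.} {\it If $p\ge4$ and $0\le a\le b$, then}
\begin{equation}
\E\,\varphi(X_a,X_b)\ \ge\ 2\int_a^be^{-3s-4(b-s)}\,ds .
\label{lem2}
\end{equation}

\bigskip
{\it Proof} of the lemma. We use two differential inequalities on $\Sigma$. The
first is Simons' identity \cite{S} combined with the matrix inequality of Li and
Li \cite{LL}. In every codimension it reads
$\frac12\Delta_\Sigma S\ge(p-1)S-\frac32S^2$, whence
\begin{equation}
\Delta_\Sigma S\ge\bigl(2(p-1)-3K\bigr)S .
\label{simons}
\end{equation}
The second states that, for fixed $\xi\in\Sigma$, the function
$\varphi=\varphi(\xi,\cdot)$ satisfies
\begin{equation}
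\Delta_\Sigma\varphi\ge2S-4S\varphi\ge 2S-4K\varphi .
\label{tilt}
\end{equation}

To prove (\ref{tilt}), take $\eta\in\Sigma$ and an orthonormal basis
$e_1,\dots,e_p$ of $T_\eta\C$. Let $A$ be the second fundamental form of $\C$ at
$\eta$, so that $|A|^2=S=S(\eta)$. Define symmetric operators $N$ and $L$ on
$\R{n}$ by
$$
\langle Nw,w\rangle=\sum_{i,j}\langle A(e_i,e_j),w\rangle^2,\qquad
\langle Lw,w\rangle=\sum_i|A(P_\eta w,e_i)|^2 .
$$
Both are nonnegative and have trace $S$. The first vanishes on the tangent space
and the second on the normal space. Hence $N\le SQ_\eta$ and $L\le SP_\eta$.

For a constant vector $w$, the harmonic function $\langle w,x\rangle$ on $\C$ has
gradient $P_xw$ and Hessian $\langle A,w\rangle$. By the Gauss equation,
${\rm Ric}(P_\eta w,P_\eta w)=-\langle Lw,w\rangle$. Bochner's formula therefore
gives, at $x=\eta$,
$$
\tfrac12\Delta|P_xw|^2=\langle Nw,w\rangle-\langle Lw,w\rangle .
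$$
We sum over an orthonormal basis of the normal space at $\xi$. Since $\varphi$ is
homogeneous of degree zero, we obtain
\begin{align*}
\tfrac12\Delta_\Sigma\varphi
&=\tr(NQ_\xi)-\tr(LQ_\xi)=S-\tr(NP_\xi)-\tr(LQ_\xi)\\
&\ge S-S\tr(Q_\eta P_\xi)-S\tr(P_\eta Q_\xi)=S-2S\varphi .
\end{align*}
This proves (\ref{tilt}).

From (\ref{simons}) and $S(Y_0)=K$ we get
$$
\E\,S(Y_\sigma)\ge K\,e^{(2(p-1)-3K)\sigma}.
$$
Fix $\alpha\ge0$ and put $f(\beta)=\E\,\varphi(Y_\alpha,Y_\beta)$ for
$\beta\ge\alpha$. Then $f(\alpha)=0$. By the Markov property and (\ref{tilt}),
$f'(\beta)\ge2\,\E\,S(Y_\beta)-4Kf(\beta)$. Integration gives
\begin{equation}
\E\,\varphi(Y_\alpha,Y_\beta)\ge
2K\int_\alpha^\beta e^{(2(p-1)-3K)\sigma-4K(\beta-\sigma)}\,d\sigma .
\label{ang}
\end{equation}

We return to the cone by means of (\ref{skew}). As $Y$ is independent of the
radial process, we may condition on the latter and apply (\ref{ang}) with
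$\alpha=T_a$, $\beta=T_b$. We substitute $\sigma=T_s$, so that
$K\,d\sigma=(r_0/r_s)^2\,ds$. The result is
\begin{equation}
\E\,\varphi(X_a,X_b)\ge2\int_a^b\E\,e^{Z_s}\,ds\ge2\int_a^be^{\E Z_s}\,ds,
\label{jens}
\end{equation}
where
$$
Z_s=-2\ln\frac{r_s}{r_0}+\bigl(2(p-1)-3K\bigr)T_s-4K(T_b-T_s).
$$

It remains to estimate $\E Z_s$. In $\R{p}\setminus\{0\}$ we have
$\Delta r^{-2}=2(4-p)r^{-4}\le0$. Thus $r_s^{-2}$ is a nonnegative
supermartingale and $K\,\E\,r_s^{-2}\le1$. It follows that
$$
K\,\E\,T_s\le s,\qquad K\,\E\,(T_b-T_s)\le b-s .
$$
Next, $\Delta\ln r=(p-2)r^{-2}$. The local martingale $\ln(r_s/r_0)-(p-2)T_s$ has
the integrable quadratic variation $2T_s$, so it is a martingale, and
$\E\ln(r_s/r_0)=(p-2)\,\E\,T_s$. The terms containing $p$ now cancel:
$$
\E Z_s=(2-3K)\,\E\,T_s-4K\,\E\,(T_b-T_s)\ge-3s-4(b-s).
$$
Together with (\ref{jens}) this proves the lemma.

\medskip
{\it Proof} of Theorem 1. We argue by induction on $p$. If $p=1$, the cone is a
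finite union of rays with integer multiplicities whose directions sum to zero.
It is then a line of multiplicity one, or $\Theta(\C)\ge3/2$.

Let $p\ge2$, and suppose that $\Theta(\C)<\vartheta$. By (i), (ii) and the
induction hypothesis, $\C$ has density $1$ at every point $z\ne0$ of its support.
By (iii), $\C$ is the cone of multiplicity one over a closed embedded minimal
submanifold $\Sigma\subset S^{n-1}$. The cone over each component of $\Sigma$ has
density at least $1$, so $\Sigma$ is connected. If $\Sigma$ is totally geodesic,
as it always is for $p=2$, then $\C$ is a plane. Assume that $\Sigma$ is not
totally geodesic.

If $p=3$, we use the heat trace comparison of \cite{CLY}. It states that the
eigenvalues $\lambda_j$ of the surface $\Sigma$ satisfy
$$
\sum_{j\ge0}e^{-\lambda_jt}\le\frac{\vol\Sigma}{4\pi}\sum_{j\ge0}(2j+1)e^{-j(j+1)t},
\qquad t>0 .
$$
Since $\Sigma$ is not a great sphere, at least four coordinate functions are
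linearly independent on it, and they have eigenvalue $2$. Choose $e^{-2t}=1/4$.
The left side is then at least $1+4\cdot\frac14=2$, and the series on the right is
$1+\frac34+\frac5{64}+\frac7{4096}+\dots<1.83$. Hence
$\Theta(\C)=\vol\Sigma/4\pi>1.09>\vartheta$, a contradiction.

If $p\ge4$, Lemmas 1 and 2 give
$$
\ln\Theta(\C)\ge\iiint\limits_{0<a<s<b<t}e^{-3s-4(b-s)}\,\frac{da\,ds\,db}{(t-a)^2}.
$$
The measure $(t-a)^{-2}\,da\,ds\,db$ on this simplex has total mass $t/2$. After
normalization, $a$ is uniformly distributed on $(0,t)$, and for given $a$ both
$s-a$ and $b-s$ have mean $(t-a)/3$. So $s$ has mean $2t/3$ and $b-s$ has mean
$t/6$. By Jensen's inequality,
$$
\ln\Theta(\C)\ge\frac t2\,e^{-8t/3}.
$$
For $t=3/8$ the right side equals $3/(16e)=\ln\vartheta$, again a contradiction.
This completes the induction.

The last assertion of the theorem follows by taking the cone over $\Sigma^m$,
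counted with multiplicity. Its density is $\vol\Sigma/\vol S^m$.

\vspace*{1cm}
\noindent
{\bf 2. The weighted estimate for the ends}
\vspace*{0.5cm}

We now apply Theorem 1 to the tangent cones at infinity of the separate ends.

\bigskip
{\bf Theorem 2.} {\it Let $\M$ be a properly immersed minimal surface in $\R{n}$
of dimension $p\ge2$, with compact or empty boundary, and let $V_p(\M)<\infty$.
Then $\M$ has finitely many ends. Each of them is simple or has density at least
$\vartheta$, and}
$$
\ell(M)+(\vartheta-1)\,\ell^*(M)\le\frac{V_p(\M)}{\omega_p}.
$$

\bigskip
{\it Proof.} Let $R$ be a regular value of $|x|$ with
$x(\partial M)\subset B_0(R)$, and let $D$ be a component of $\{|x|>R\}$. Since
$|x|^2$ is subharmonic, $|x|$ is unbounded on $D$. The closure of $D$ is a
properly immersed minimal surface with compact or empty boundary, so it has a
density $\Theta(D)\le\Theta(\M)<\infty$.

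Choose points $m_j\in D$ with $R_j=|x(m_j)|\to\infty$. For large $j$ the ball of
radius $R_j/2$ about $x(m_j)$ misses $x(\partial D)$ and lies in $B_0(3R_j/2)$.
The monotonicity formula in this ball shows that $\Theta(D)\ge3^{-p}>0$.

Consider the integral varifolds defined by the immersions $x/R_j$ of $D$. Their
masses in $B_0(r)$ tend to $\Theta(D)\,\omega_pr^p/p$ for every $r>0$. Their first
variations have total mass at most $R_j^{1-p}\vol\partial D$, which tends to zero.
By Allard's compactness theorem \cite{A}, a subsequence converges to a stationary
integral varifold $\C$. Its mass in $B_0(r)$ is $\Theta(D)\,\omega_pr^p/p$ for all
$r$. By the equality case of the monotonicity formula, $\C$ is a minimal cone, and
$\Theta(\C)=\Theta(D)$. Theorem 1 now gives
\begin{equation}
\Theta(D)=1\qquad\mbox{or}\qquad\Theta(D)\ge\vartheta .
\label{alt}
\end{equation}

The components $D$ are disjoint, so their number $l(R)$ is at most $\Theta(\M)$,
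and their densities add up to $\Theta(\M)$. If a compact set $F$ lies in
$\{|x|\le R\}$, then every component of $M\setminus F$ that is not relatively
compact contains one of the sets $D$. Therefore $l(R)$ is nondecreasing and
equals $\ell(M)$ for all large $R$. For such $R$ the sets $D$ represent the ends.
Increasing $R$ changes each of them by a relatively compact set, which does not
affect its density. Summing (\ref{alt}) over the ends, we obtain
$$
\Theta(\M)\ge\bigl(\ell(M)-\ell^*(M)\bigr)+\vartheta\,\ell^*(M).
$$
In view of (\ref{dens}), the theorem is proved.

\medskip
In particular, the equality case of Chen's estimate is isolated, uniformly in $p$
and $n$.

\bigskip
{\bf Corollary 1.} {\it Under the assumptions of Theorem 2, suppose that
$V_p(\M)\le(\ell(M)+0.07)\,\omega_p$. Then all ends of $\M$ are simple and
$V_p(\M)=\ell(M)\,\omega_p$.}

\bigskip
{\it Example} 1. The following construction is known from special Lagrangian
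geometry \cite{J}, \cite{Ha}. Let $\Sigma\subset S^{n-1}$ be a closed connected
embedded minimal submanifold of dimension $p-1$. Let $\gamma$ be the branch
$0<\arg\zeta<\pi/p$ of the curve ${\rm Im}\,\zeta^p=1$ in $\mathbb C$,
parametrized by arc length $s$. Define $\M_\Sigma$ by
$$
x(s,\xi)=\gamma(s)\,\xi\in{\mathbb C}^n=\R{2n},\qquad s\in{\mathbb R},\quad\xi\in\Sigma .
$$
This is a proper embedding with induced metric $ds^2+|\gamma|^2g_\Sigma$. From
$\Delta_\Sigma\xi=-(p-1)\xi$ we find
$$
\Delta x=\Bigl(\gamma''-(p-1)\frac{\gamma^\bot}{|\gamma|^2}\Bigr)\xi,
$$
where $\gamma^\bot$ is the component of $\gamma$ normal to the curve. The
expression in parentheses vanishes exactly on the geodesics of the metric
$|\zeta|^{2p-2}|d\zeta|^2=p^{-2}|d(\zeta^p)|^2$. Since $\gamma^p$ runs along a
straight line, $\M_\Sigma$ is minimal. For $R>1$ its volume in $B_0(R)$ is
$$
\vol\Sigma\int_{|\gamma|<R}|\gamma|^{p-1}\,ds=\frac2p\sqrt{R^{2p}-1}\,\vol\Sigma .
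$$
Thus $\M_\Sigma$ has no boundary and has two ends, each of density
$\vol\Sigma/\omega_p$.

\medskip
{\it Remark} 1. Suppose that (\ref{main}) holds with a constant $\theta$ in place
of $\vartheta$ for all surfaces without boundary. Example 1 then gives
$\vol\Sigma\ge\theta\,\omega_p$ whenever $\Sigma$ is not totally geodesic. For the
Clifford products $S^k(1/\sqrt2)\times S^k(1/\sqrt2)$ the ratio
$\vol\Sigma/\omega_{2k+1}$ tends to $\sqrt2$, so $\theta\le\sqrt2$. The induction
in the proof of Theorem 1 then shows that Theorem 1 holds with $\theta$ as well.
Hence Theorems 1 and 2 have the same best constant, and it lies in
$[\vartheta,\sqrt2\,]$. We have not been able to prove that it equals $\sqrt2$.

For hypersurfaces the induction stays in codimension one, and one may use
\cite{O} in place of Lemmas 1 and 2. For $p\ge5$ this replaces $\vartheta$ by the
least density of a $p$-dimensional cone over a Clifford product. That value is
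attained by the part of the cone outside a ball.

\medskip
It is asked in \cite[Remark 1]{T} whether the values of $V_p(\M)/p$ on minimal
surfaces without boundary form a discrete set. Example 1 shows that for $p\ge3$
they do not.

\bigskip
{\bf Corollary 2.} {\it For every $p\ge3$ there are connected properly embedded
$p$-dimensional minimal surfaces $\M_g\subset\R{p+5}$ without boundary such that
$V_p(\M_g)<4\omega_p$ and $V_p(\M_g)\to4\omega_p$ as $g\to\infty$.}

\bigskip
{\it Proof.} Lawson's embedded minimal surface $\Sigma_g=\xi_{g,1}\subset S^3$ of
genus $g$ has area less than $8\pi$ \cite{K}. This area is at least the infimum of
the Willmore energy in genus $g$, which tends to $8\pi$ \cite{KLS}. Take
$\M_g=\M_{\Sigma_g}\times\R{p-3}$. A Euclidean factor does not change the density,
so $\Theta(\M_g)=\vol\Sigma_g/2\pi$, and the assertion follows from (\ref{dens}).

\medskip
The limit $4\omega_p$ is itself a value of $V_p$. It is attained by the product of
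the complex curve $w=\zeta^4$ with $\R{p-2}$.

\vspace*{1cm}
\noindent
{\bf 3. Integral-geometric averages and the number of ends}
\vspace*{0.5cm}

Let $\M$ have no boundary, and let $z\notin x(M)$. Denote by $\N(z)$ the number of
points of $M$ that are mapped into an $(n-p)$-plane through $z$, averaged over
all such planes with respect to the invariant probability measure. Theorem 1 and
Lemma 2 of \cite{T} together state that
$$
V_p(\M)\le\frac p2\,\omega_{p+1}\,\N(z).
$$
We combine this with our Theorem 2 and with the inequality
$\Gamma(y+\frac12)\le\sqrt y\,\Gamma(y)$.

\bigskip
{\bf Corollary 3.} {\it Let $\M$ be a properly immersed $p$-dimensional minimal
surface in $\R{n}$ without boundary, and let $\N(z)\le k$ for some
$z\notin x(M)$. This holds, for instance, if every $(n-p)$-plane through $z$ meets
$\M$ in at most $k$ points, counted with multiplicity. Then}
$$
\ell(M)+(\vartheta-1)\,\ell^*(M)\ \le\ \frac{p\,\omega_{p+1}}{2\,\omega_p}\,k
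\ \le\ k\sqrt{\frac{\pi(p+1)}2}.
$$

\bigskip
{\it Remark} 2. Under the assumption $\N(z)\le k$, the coefficient
$p\,\omega_{p+1}/2\omega_p$ is optimal up to the factor $\pi/2$ for every $p$.
Indeed, let $\Sigma$ in Example 1 be a great sphere, so that $\ell(M)=2$ and
$\ell^*(M)=0$. The radial projection of $\M_\Sigma$ to the unit sphere is the
embedding $(\psi,\xi)\mapsto e^{i\psi}\xi$, $0<\psi<\pi/p$, whose volume is
$\pi\omega_p/p$. By the spherical Crofton formula this volume equals
$\frac12\omega_{p+1}\N(0)$. For $k=\N(0)$ the first inequality of Corollary 3
therefore reads $2\le\pi$.

\end{document}
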